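# THE JAMMING LIMIT FOR RANDOM SEQUENTIAL ADSORPTION OF LONG RODS IN THREE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

Rods of unit diameter and length $\alpha$ arrive in $\mathbb R^3$ with uniformly random positions and directions, and each is kept unless it overlaps a rod kept earlier. We prove that the volume fraction at jamming is
$$\frac{3\log\alpha+5\log\log\alpha+O(1)}{2\alpha}\qquad\text{as }\alpha\to\infty .$$

We also prove that the density follows the large-degree limit of the Bethe lattice solution up to times of order $\alpha^3(\log\alpha)^5$, and that the jammed packing is asymptotically homogeneous and isotropic on the scale of one rod length.

**1. Introduction.** In *random sequential adsorption* (RSA), particles arrive one at a time in random positions, and a particle is permanently accepted if it overlaps none of those accepted before it. The first question about any such model is how much space is filled at *jamming*, when nothing more will fit. The answer is known on the line [15]. It is also known on regular trees, where Penrose and Sudbury [13] derive it from forward equations and use it to bound the jamming limit on lattices. For convex particles in two or three dimensions there are general limit theorems [12, 16], but the values of jamming limits come from simulation; see the survey [3].

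This article treats long, randomly oriented rods in three dimensions, a basic model for short-fibre materials. Two laws have been proposed for the volume fraction of a random packing of rods of aspect ratio $\alpha$. Philipse's random contact equation [14] gives a constant multiple of $1/\alpha$, while Parkhouse and Kelly [11] argued for $2(\log\alpha)/\alpha$. Both are heuristic, and both were intended for physical piles of fibres. RSA of elongated particles in three dimensions has been simulated by Sherwood [17], among others. We know of no rigorous determination of its jamming limit, even up to a power of $\alpha$.

We show that for RSA the logarithm is present and its coefficient is $3/2$. We also find the second term, and the whole time-evolution of the suitably normalized density, up to a bounded error.

There are two main obstacles. First, the mean-field solution is unstable, because parallel rods obstruct each other less than crossed ones. In equilibrium this produces Onsager's nematic phase [7, 10]. In RSA it makes small disturbances grow roughly like $t^{1/8}$. The noise has size $\alpha^{-1/2}$ and the process runs until about time $\alpha^3$, so the instability is outrun only because $3/8<1/2$. The proof must therefore use the actual growth rate. Second, a sharp upper bound requires following the process until only boundedly many holes remain in each excluded volume, and by then concentration estimates are of no use.

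We borrow several ideas. Following a greedy process by martingales is the differential equation method; see Bennett and Bohman [1]. That overlaps of neighborhoods can stay relatively small as the available set shrinks is central to the sphere packing construction of Campos, Jenssen, Michelen and Sahasrabudhe [2]. Our upper tail bounds use high moments, as in [6].

The closest earlier work is that of Keevash [8] on random greedy hypergraph matching; he reports that the case of triangle removal was also solved in an OpenAI manuscript. From [8] we take the plan of freezing the process shortly before its end, coupling the remainder to a covering tree through a backward query (which goes back to [9, 19]), and deducing stability on the tree from mixing estimates. The theorem in [8] assumes that perturbations grow only polynomially in logarithmic time, and it starts from a discrete structure supplied by earlier work. Here perturbations grow exponentially in logarithmic time, the frozen state has to be reached first, and the holes have a continuum of shapes and sizes.

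## 2. Definitions and main results.

2.1. *Definitions.* A rod $x$ has a center $p_x\in\mathbb R^3$ and a direction $u_x$, which is a unit vector up to sign. Its axis is $I_x:=p_x+[-\alpha/2,\alpha/2]u_x$, and $\ell_x$ is the line containing $I_x$. The rod occupies the points within distance $1/2$ of $I_x$. We write $x\sim y$ if two rods overlap, and set $N(x):=\{y:y\sim x\}$.

Take segments of lengths $a,a'$ and directions $u,u'$. By Steiner's formula, the translations bringing one within distance $r$ of the other have volume
$$2raa'|u\times u'|+\pi r^2(a+a')+4\pi r^3/3. \tag{1}$$
So the mean excluded volume of a rod is $v:=\pi\alpha^2/2+2\pi\alpha+4\pi/3$. Let $du$ be the uniform probability measure on directions, and set $\mu:=v^{-1}dp\,du$. Then $\mu(N(x))=1$.

Rods arrive as a Poisson process with intensity $\mu(dx)\,dt$, $t\ge0$. An arrival is accepted if it overlaps no rod accepted earlier. Define a *chain* to be a sequence of arrivals with decreasing times, each overlapping the next. The mean number of chains of $n$ arrivals before time $t$ that start in a set $V$ is $\mu(V)t^n/n!$. Hence the process is well defined, as in [12, 13].

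Let $A_t$ be the set of *available* rods, meaning those which overlap no rod accepted by time $t$. By invariance under rigid motions, the rods accepted by time $t$ have intensity measure $\rho(t)\mu$, where
$$\rho(t)=\int_0^tP[x\in A_s]\,ds .$$
The fraction of space they occupy is
$$\phi(t)=\frac{\pi\alpha/4+\pi/6}{v}\,\rho(t)=\frac{1+O(1/\alpha)}{2\alpha}\,\rho(t). \tag{2}$$

2.2. *Results.* Our main result gives the jamming limit.

THEOREM 1. *As $\alpha\to\infty$,*
$$\phi(\infty)=\frac{3\log\alpha+5\log\log\alpha+O(1)}{2\alpha}.$$

It follows from a description of the whole evolution. Set
$$\lambda:=\log\alpha,\qquad T:=\alpha^3\lambda^5 .$$

THEOREM 2. *There are constants $c,C>0$ such that for all large $\alpha$,*
$$|\rho(t)-\log(1+t)|\le C(\alpha^{-c}+t/T),\qquad 0\le t\le T,$$
*and $\rho(\infty)-\rho(T)\le C$.*

The next result says that the rods do not form aligned domains on the scale of their own length.

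THEOREM 3. *Let $V$ be a bounded Borel set of pairs $(p,u)$, of measure $|V|$ under $dp\,du$. Let $n_\alpha(V)$ be the number of rods $x$ in the jammed packing with $(p_x/\alpha,u_x)\in V$. Then, as $\alpha\to\infty$,*
$$\frac{n_\alpha(V)}{\alpha\log\alpha}\longrightarrow\frac6\pi|V|\qquad\text{in }L^1 .$$

2.3. *Remarks.* For blocking RSA on the $(k+1)$-regular tree, the occupation probability is $\frac12(1-(1+(k-1)t)^{-2/(k-1)})$; see [13], Theorem 12. Replacing $t$ by $t/k$, multiplying by $k$ and letting $k\to\infty$ gives $\log(1+t)$. So Theorem 2 says that the Bethe lattice solution is asymptotically exact for long rods at times $o(T)$.

The value of $T$ can be understood as follows. A rod has five degrees of freedom. Near jamming, an available rod can move sideways by about $1/\lambda$, tilt by about $1/(\alpha\lambda)$, and slide lengthwise by about $\alpha/\lambda$. A typical hole therefore has $\mu$-measure of order $1/T$, and is filled at a time of order $T$.

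We make no claim about mechanically stable packings. Nor do we treat the plane, where needles are predicted to align and to behave quite differently [18].

2.4. *Conventions.* Throughout, $\alpha$ is large and $C,c$ denote positive constants which may change from line to line. They are absolute in Section 3. Later they may depend on a small fixed parameter $\varepsilon$, unless declared absolute. An event holds *with high probability* (w.h.p.) if it fails with probability $O(\alpha^{-k})$ for every $k$. For a function $w$ we write $w(F):=\int_Fw\,d\mu$.

The probability of a chain of at least $\alpha^5$ arrivals before time $T$, starting in a given region of diameter $O(\alpha)$, is $O(e^{-\alpha})$. So for events in such a region up to time $T$, we may replace $\mathbb R^3$ by a torus of side $\alpha^7$, with error $O(e^{-\alpha})$. Sections 3–6 take place on this torus, and $X$ denotes its space of rods.

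## 3. Geometrical estimates.

3.1. *Overlaps of neighborhoods.* Set $I_x^+:=p_x+[-\alpha,\alpha]u_x$ and $N^+(x):=\{y:\operatorname{dist}(I_x^+,I_y^+)\le2\}$. This is the overlap relation for rods of twice the size, so $\mu(N^+(x))=8$.

Let $K$ and $K_+$ be the integral operators with the symmetric kernels $\mathbf 1\{y\in N(x)\}$ and $\mathbf 1\{y\in N^+(x)\}$. We write $K^n(x,y)$ for the kernel of $K^n$, and similarly for $K_+$. Thus $K_+^2(x,y)=\mu(N^+(x)\cap N^+(y))$. Define
$$\Delta(x,y):=\max_{q\in I_y}\operatorname{dist}(q,\ell_x),\qquad V_r(x):=\{y:\Delta(x,y)\le r,\ |p_x-p_y|\le12\alpha\}.$$

LEMMA 4. *For all $r\ge1$ and $x,x',y\in X$,*
$$\mu(V_r(x))\le Cr^4\alpha^{-3},\qquad \mu(V_r(x)\cap N^+(x'))\le Cr^3\alpha^{-3}, \tag{3}$$
$$K_+^2(x,y)\le C\,\frac{\log(2+\Delta(x,y))}{1+\Delta(x,y)}\,\mathbf 1\{|p_x-p_y|\le5\alpha\}, \tag{4}$$
$$K_+^3(x,y)\le C\lambda/\alpha,\qquad K_+^6(x,y)\le C/\alpha. \tag{5}$$

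PROOF. If $y\in V_r(x)$, then $u_y$ is within angle $Cr/\alpha$ of $u_x$. Given $u_y$, the center $p_y$ lies in a cylinder parallel to $u_y$, of radius $Cr$ and length $C\alpha$. The further condition $y\in N^+(x')$ confines $p_y$ to a slab of width 4 parallel to $u_y$. This gives (3).

The rods $z$ for which $I_z^+$ passes within distance 3 of a point $q$ have measure $O(1/\alpha)$, and their directions are uniform. Such a rod can lie in $N^+(x)$ only if $u_z$ is within angle $C/(1+\operatorname{dist}(q,\ell_x))$ of a plane containing $q$ and $\ell_x$. Cutting $I_y^+$ into pieces of length about 1, we obtain
$$K_+^2(x,y)\le\frac C\alpha\int_{I_y^+}\frac{dq}{1+\operatorname{dist}(q,\ell_x)} . \tag{6}$$
Also $K_+^2(x,y)=0$ unless $|p_x-p_y|\le5\alpha$. Along $I_y^+$, the distance to $\ell_x$ is the norm of an affine function. It is therefore at most $r$ on a fraction at most $Cr/\Delta(x,y)$ of $I_y^+$. This gives (4).

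Summing (4) over dyadic values of $1+\Delta$, up to $C\alpha$, and using the second bound in (3), gives the first bound in (5).

For fixed $q$,
$$\int_{|p_x-q|\le6\alpha}(1+\operatorname{dist}(q,\ell_x))^{-3/2}\mu(dx)\le\frac C\alpha\int_0^{6\alpha}\frac{r\,dr}{(1+r)^{3/2}}\le C\alpha^{-1/2}.$$
By (6) and Minkowski's inequality, $\|K_+^2(\cdot,y)\|_{3/2}\le C\alpha^{-1/3}$. By Young's inequality for symmetric kernels and Hölder's inequality, $K_+^2$ maps $L^{3/2}$ to $L^3$, and $L^3$ to $L^\infty$, each with norm at most $C\alpha^{-1/3}$. Applying it twice to $K_+^2(\cdot,y)$ gives the second bound in (5). $\square$

3.2. *Small displacements.* Let $d(x,y)$ be the measure of the symmetric difference of $N(x)$ and $N(y)$, so that $\mu(N(x)\setminus N(y))=d(x,y)/2$. Let $B(x,r)$ be the closed ball for $d$.

LEMMA 5. *There are a constant $r_0\in(0,1)$ and sets $N^-(x)$ with the following properties.*

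(i) *$cr^5\alpha^{-3}\le\mu(B(x,r))\le Cr^5\alpha^{-3}$ for $1/(2\lambda)\le r\le2r_0$.*

(ii) *If $x\sim y$, $d(x,x')\le2r_0$ and $d(y,y')\le2r_0$, then $y'\in N^+(x')$.*

(iii) *$\mu(N^-(x))\ge1-C/\lambda$, and $B(x,2r_0)\subset N^-(x)\subset N(y)$ for all $y\in B(x,1/\lambda)$.*

PROOF. Set $\eta(x,y):=\Delta(x,y)+|p_x-p_y|/\alpha$. For small $r$, let $N_r(x)$ be the set of rods whose axes come within $1-2r$ of the central part of $I_x$ of length $(1-4r)\alpha$. By (1), $\mu(N_r(x))\ge1-Cr$. If $\eta(x,y)\le r$, then $N_r(x)\subset N(x)\cap N(y)$. Hence $d\le C\eta$.

We claim that conversely
$$d\ge c\min(1,\eta)-C/\alpha. \tag{7}$$
If $\eta$ exceeds a large constant, this follows from (4). Otherwise, take $x$ vertical and centered at the origin. Let $y$ have center $(a,\alpha b)$ and direction parallel to $(q/\alpha,1)$, where $a,q\in\mathbb R^2$. Then $|a|+|b|+|q|$ is bounded and comparable to $\eta$.

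Consider rods $z$ at an angle of at least $\pi/4$ to the vertical. The line $\ell_z$ lies in a vertical plane $\{p:n\cdot p=\beta\}$, with $n$ a horizontal unit vector. Let $\alpha h$ be the height of its point nearest to $\ell_x$, and require this point to lie in the middle half of $I_z$. Under $\mu$, the triple $(n,\beta,h)$ for such rods has a density bounded above and below. Up to errors $O(1/\alpha)$ in the inequalities,
$$z\sim x\iff|\beta|\le1,\ |h|\le\tfrac12;\qquad z\sim y\iff|\beta-n\cdot(a+(h-b)q)|\le1,\ |h-b|\le\tfrac12 .$$
The conditions on $h$ give $d\ge c\min(1,|b|)-C/\alpha$. If $|b|\le1/2$, then integrating over $\beta$, $n$ and the common range of $h$ gives $d\ge c(|a|+|q|)-C/\alpha$. This proves (7).

Now (i) holds for small $r_0$, because $\mu\{y:\eta(x,y)\le r\}$ is comparable to $r^5\alpha^{-3}$. If $d(x,x')\le2r_0$, every point of $I_x$ is within $1/2$ of $I_{x'}^+$, which gives (ii). For (iii), take $N^-(x):=N_{C/\lambda}(x)$. $\square$

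3.3. *The growth rate of perturbations.*

LEMMA 6. *For $\sigma\ge0$, the operator $e^{-\sigma K}$ has norm at most $Ce^{0.129\sigma}$ on bounded functions on $X$.*

PROOF. We first show that $K\ge-0.128$ on $L^2(X)$. On the Fourier mode with wave vector $k$, the operator $K$ acts on functions of direction. Its kernel is $v^{-1}$ times the Fourier transform of the excluded body for directions $u,u'$. By (1), this body differs in volume by $O(\alpha)$ from the prism of thickness 2 about the parallelogram spanned by the two axes. Let $n$ be the unit normal to the parallelogram, and set $\operatorname{sinc}z:=(\sin z)/z$. Up to a uniform error $O(1/\alpha)$, the kernel is
$$\frac4\pi|u\times u'|\,f(u)f(u')\operatorname{sinc}(k\cdot n),\qquad f(u):=\operatorname{sinc}(\alpha k\cdot u/2).$$

If $|k|>\alpha^{-1/2}$, then $\int f^2du=O(\alpha^{-1/2})$, so the Hilbert–Schmidt norm is $O(\alpha^{-1/2})$.

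If $|k|\le\alpha^{-1/2}$, then $\operatorname{sinc}(k\cdot n)=1+O(1/\alpha)$. Since $|f|\le1$, it suffices to bound from below the operator with kernel $(4/\pi)|u\times u'|$. This has eigenvalue 1 on constants. Its other eigenspaces are the spherical harmonics of even positive degree, and have dimension at least 5. Its squared Hilbert–Schmidt norm is $32/(3\pi^2)$. So each other eigenvalue $\kappa$ satisfies $5\kappa^2\le32/(3\pi^2)-1$, whence $|\kappa|<0.1272$. This proves the $L^2$ bound.

Now write
$$e^{-\sigma K}=\sum_{n<12}(-\sigma K)^n/n!+K^6g(K)K^6 .$$
By Taylor's theorem, $|g|\le\sigma^{12}e^{0.128\sigma}$ on the spectrum of $K$. By (5) and Cauchy–Schwarz, the kernel of the last term is bounded by $C\alpha^{-1}\sigma^{12}e^{0.128\sigma}$. The rods with centers within $20\alpha\sigma$ of $p_x$ have measure $O(\alpha\sigma^3)$. The remaining rods are reached from $x$ only by terms of the exponential series with $n\ge10\sigma$, and these have total norm $O(1)$. So the norm is at most $C(1+\sigma)^{15}e^{0.128\sigma}$. $\square$

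3.4. *Cells.* Choose a maximal $(1/\lambda)$-separated set in $(X,d)$, and call its elements *sites*. Partition $X$ into the corresponding Voronoi *cells*, and let $[x]$ be the site of the cell containing $x$. By Lemma 5, each cell has measure comparable to $1/T$, and
$$N^-([x])\subset N(x)\subset N^+([x]).$$

Define
$$\omega(x,y):=K_+^2([x],[y]),\qquad D_r(x):=\{y:\omega(x,y)\ge1/r\}.$$
The relation $y\in D_r(x)$ is symmetric and depends only on the two cells. By (4), $\omega(x,y)\le C\lambda/(1+\Delta(x,y))$. Hence, for $r\ge1$, the set $V_{C\lambda r}(x)$ contains $D_r(x)$, and indeed contains $\bigcup_{y\in D_r(x)}D_r(y)$. By (3),
$$\mu(D_r(x))\le\lambda^Cr^4\alpha^{-3},\qquad \mu(D_r(x)\cap N^+(x'))\le\lambda^Cr^3\alpha^{-3},\qquad \int_{N^+(x')}\omega(x,\cdot)\,d\mu\le\frac{C\lambda}\alpha. \tag{8}$$

## 4. Analysis of the early stage.

In this section and the next, time is measured by $\tau:=\log(1+t)$. Set $w_\tau:=e^\tau\mathbf 1_{A_t}$. In the new time scale, rods are accepted with stochastic intensity $w_\tau(z)\mu(dz)\,d\tau$. Fix a small $\varepsilon>0$, and set
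$$\tau_0:=(3-\varepsilon)\lambda,\qquad M_\tau:=\alpha^3e^{-\tau},\qquad R:=\alpha^{\varepsilon/7},\qquad\delta:=\alpha^{-0.14\varepsilon}.$$
Thus $R\le M_\tau^{1/7}$ for $\tau\le\tau_0$, and $\lambda^C/R=o(\delta)$.

*Terminology.* Rods $x,y$ are *near* if $y\in D_R(x)$, and are *distant* otherwise. A rod (or its cell) is *clean* if no rod near it has been accepted. A set of rods is *free* if none of its members has been accepted.

For a site $x$, let $\mathcal F(x)$ consist of the intersections of $N^+(x)$ with Boolean combinations of at most three sets of the form $N(y)$ or $N^\pm(y)$. A set $F\in\mathcal F(x)$ is *unshielded* if $F\cap N(z)=\varnothing$ for every accepted $z$ near $x$.

Let $\zeta$ be the infimum of the times $\tau\le\tau_0$ at which the following fails for some site $x$ and some $F\in\mathcal F(x)$:
$$w_\tau(F)\le\mu(F)+\delta,\qquad\text{and}\qquad w_\tau(F)\ge\mu(F)-\delta\ \text{ if }F\text{ is unshielded}. \tag{9}$$
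If there are no such times, set $\zeta:=\infty$.

PROPOSITION 7. *W.h.p., $\zeta=\infty$.*

We often need an estimate for all rods, all sets in $\mathcal F(x)$ and all times simultaneously. The sets $N(y)$ and $N^\pm(y)$ vary with $y$ in a Lipschitz manner in measure, with constant $\alpha^C$. Also $w\le\alpha^3$, at most $\alpha^C$ rods are accepted, and the available and clean sets decrease in time. So a union bound over a net of polynomial size always suffices, and we use this without further comment.

4.1. *Joint vacancy probabilities.* The following is an integrated form of the forward equation.

LEMMA 8. *Let $m\le\delta^{-1/3}$. For $1\le i\le m$, take a site $x_i$, a set $F_i\in\mathcal F(x_i)$ and a time $\sigma_i\le\tau_0$. Suppose that for $i\ne j$, either $x_i,x_j$ are distant or $F_i\cap F_j=\varnothing$. Let $E_i$ be the event that $\zeta\ge\sigma_i$ and that, at time $\sigma_i$, the site $x_i$ is clean and $F_i$ is free. Then*
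$$P\Big[\bigcap_iE_i\Big]\le2\exp\Big(-\sum_i\sigma_i\mu(F_i)\Big).$$

PROOF. Set $F(\sigma):=\bigcup_{i:\sigma_i\ge\sigma}F_i$. The process
$$\mathbf 1\{\text{no rod of }F(\sigma)\text{ is accepted at any time }\sigma\le\tau\}\exp\int_0^\tau w_\sigma(F(\sigma))\,d\sigma \tag{10}$$
is a martingale with mean 1. Before time $\zeta$, for distant $x_i,x_j$, (9) gives $w_\sigma(N^+(x_i)\cap N^+(x_j))\le2\delta$. So on $\bigcap E_i$, for $\sigma<\max_i\sigma_i$,
$$w_\sigma(F(\sigma))\ge\sum_{i:\sigma_i\ge\sigma}\mu(F_i)-2m^2\delta .$$
Since $m^2\delta\tau_0\to0$, the result follows. $\square$

LEMMA 9. *Fix $k$, and let $\sigma\le\tau_0$. Let $W_1,\dots,W_k$ be random functions on $X$ with values in $[0,C\lambda^5e^\sigma]$. Suppose that $E\prod_{l\le n}W_{i_l}(y_l)\le2$ for all indices $i_l$ and all pairwise distant $y_1,\dots,y_n$ with $n\le\delta^{-1/3}$. Let $f\ge0$ be a bounded function on $X^k$ which vanishes unless its arguments are pairwise distant. Then w.h.p., uniformly in the choice of $f$,*
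$$\int f\prod_iW_i(y_i)\,d\mu^k\le(1+\delta^{1/8})\Big(\int f\,d\mu^k+\sum_{I\ne\varnothing}M_\sigma^{-3|I|/8}\sup_{y_I}\int f\prod_{i\notin I}\mu(dy_i)\Big).$$

PROOF. Let $Y$ be the left side, let $\bar Y$ be the last bracket, and set $m:=\lfloor\delta^{-1/4}\rfloor$. Expand $Y^m$ as an integral over $m$ successive $k$-tuples. In each tuple, let $I$ index the points that are near some point of an earlier tuple, and bound $W_i$ at these points by its maximum. The other points are pairwise distant, so the product over them has mean at most 2.

Integrate out the tuples from last to first. By (8), each coordinate in $I$ contributes at most
$$km\,\lambda^CR^4\alpha^{-3}\cdot C\lambda^5e^\sigma\le M_\sigma^{-3/8}.$$
Hence $EY^m\le2\bar Y^m$, and Markov's inequality completes the proof. $\square$

By Lemma 8 with $F_i=N(y_i)$, the hypotheses of Lemma 9 hold for the functions
$$\tilde w_\sigma(y):=w_\sigma(y)\mathbf 1\{y\text{ is clean at time }\sigma,\ \zeta\ge\sigma\},$$
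taken at any $k$ times, with the largest time used in the conclusion.

4.2. *Rods lying alongside accepted rods.* Let $U_\tau(r)$ be the union of the sets $D_r(z)$ over rods $z$ accepted by time $\tau$. Thus $U_\tau(R)$ is the unclean set. Let $\mathcal R:=\{R,2R,4R,\dots\}\cap[R,\alpha^{3/7}]$.

LEMMA 10. *W.h.p., for all $\tau\le\zeta\wedge\tau_0$, all $r\in\mathcal R$ and all sites $x,y$,*
$$\mu(U_\tau(r)\cap N^+(x))\le\lambda^Cr^4\alpha^{-3}, \tag{11}$$
$$w_\tau(N^+(x)\cap N^+(y))\le2\omega(x,y)+M_\tau^{-1/3},\qquad \int_{N^+(y)}\omega(x,\cdot)w_\tau\,d\mu\le C\lambda M_\tau^{-1/3}. \tag{12}$$

PROOF. Join two arrivals before time $\tau_0$ if they are near. By (8) and Cayley's formula, the mean number of trees on $n$ arrivals is at most $\alpha^C(\lambda^C\alpha^{-3\varepsilon/7})^{n-1}$. So w.h.p. every component has at most $\lambda$ members. Every accepted rod lies in the component of an accepted rod which was clean just before its acceptance. Call rods of the latter kind *primary*.

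Suppose $z$ is accepted and $D_r(z)$ meets $N^+(x)$. Then $\ell_z$ passes within $C\lambda r$ of $I_x^+$, and $|p_z-p_x|\le C\alpha$. A step from a rod to a near rod moves the center by at most $6\alpha$. Within distance $C\lambda\alpha$ of $p_x$, it moves the line by at most $C\lambda^2R$. So a primary rod in the component of $z$ belongs to
$$V:=\{z':\operatorname{dist}(\ell_{z'},I_x^+)\le\lambda^4r,\ |p_{z'}-p_x|\le\lambda^2\alpha\},$$
and $\mu(V)\le C\lambda^6r$.

Up to time $\zeta$, primary rods are accepted in $V$ at rate $\tilde w_\sigma(V)$. By Lemma 9, w.h.p. this rate is at most $C\lambda^6r$ throughout. By a Poisson tail bound, w.h.p. there are at most $\lambda^8r$ such primary rods, and so at most $\lambda^9r$ rods $z$ as above. The middle bound in (8) now gives (11).

Let $f$ take values in $[0,1]$ and be supported in $N^+(y)$. Use Lemma 9 for clean rods and (11) for unclean ones. This gives, w.h.p.,
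$$\int fw_\tau\,d\mu\le2\int f\,d\mu+2M_\tau^{-3/8}+\lambda^CR^4/M_\tau\le2\int f\,d\mu+M_\tau^{-1/3}.$$
Take $f=\mathbf 1_{N^+(x)\cap N^+(y)}$ and $f=\omega(x,\cdot)\mathbf 1_{N^+(y)}/8$. Since $\alpha^{-1}\le M_\tau^{-1/3}$, (12) follows from (8). $\square$

4.3. *The noise.* Set $h_\tau(y):=w_\tau(N(y))-1$. Acceptance of $z$ reduces $w(F)$ by $w(F\cap N(z))$. Let $\mathcal M_\tau(F)$ be the sum of these reductions up to time $\tau$, minus its compensator. The compensator grows at rate
$$\int w_\tau(F\cap N(z))w_\tau(z)\mu(dz)=\int_Fw_\tau(1+h_\tau)\,d\mu .$$
Between jumps, $w(F)$ grows at rate $w(F)$. Therefore
$$w_\tau(F)=\mu(F)-\int_0^\tau\!\!\int_Fw_\sigma h_\sigma\,d\mu\,d\sigma-\mathcal M_\tau(F). \tag{13}$$

LEMMA 11. *W.h.p. the following holds for all sites $x$, all $F\in\mathcal F(x)$, all $\tau\le\zeta\wedge\tau_0$, and all $r\in\mathcal R$ with $r\le M_\tau^{1/7}$. We have $\mathcal M_\tau(F)\ge-2\lambda^2/r$. If $F\cap N(z)=\varnothing$ for every $z\in D_r(x)$ accepted by time $\tau$, then also $\mathcal M_\tau(F)\le2\lambda^2/r$.*

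PROOF. Fix $r$, and stop at $\zeta\wedge\tau_0$, or when $M_\tau^{1/7}$ reaches $r$, or when (12) first fails. Split $\mathcal M(F)$ according to whether $z\in D_r(x)$.

The part with $z\notin D_r(x)$ is a martingale with jumps at most $3/r$, by (12). Its predictable quadratic variation grows at rate at most
$$\int_Fw_\sigma(y)\int_{N(y)}\big(2\omega(x,z)+M_\sigma^{-1/3}\big)w_\sigma(z)\,\mu(dz)\mu(dy)\le C\lambda M_\sigma^{-1/3}\le C\lambda r^{-2}.$$
We use Freedman's inequality [4], in continuous time [5]. A martingale started at 0, with jumps bounded by $J$ and predictable quadratic variation bounded by $Q$, reaches modulus $a$ with probability at most $2\exp(-a^2/(2Q+2Ja))$. So this part stays within $\pm\lambda^2/r$, except with probability $2e^{-c\lambda^2}$.

The part with $z\in D_r(x)$ has nonnegative jumps, which vanish under the extra hypothesis. By (8), its compensator is at most $\lambda^Cr^4/M_\tau\le\lambda^Cr^{-3}\le1/r$. $\square$

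4.4. *Stability.* Fix $\tau\le\zeta\wedge\tau_0$, and let $\Omega$ be the clean set at time $\tau$. For $\sigma\le\tau$ with $\sigma<\zeta$, define
$$L_\sigma g:=K(\mathbf 1_\Omega w_\sigma g).$$
We regard $L_\sigma$ as an operator on bounded functions on $\Omega$, with the supremum norm. Let $\Phi(\sigma',\sigma)$ be the solution operator of $dg/d\sigma=-L_\sigma g$. The next lemma shows that these random operators inherit the growth rate of $K$.

LEMMA 12. *W.h.p., for all such $\tau$ and all $\sigma\le\sigma'\le\tau$,*
$$\|\Phi(\sigma',\sigma)\|\le Ce^{0.13(\sigma'-\sigma)}.$$
*Also, if $\zeta=\infty$ and $\tau=\tau_0$, then $\|e^{-\sigma L_{\tau_0}}\|\le Ce^{0.13\sigma}$ for $0\le\sigma\le3\lambda$.*

PROOF. By (9) and (11), $L_\sigma1\le1+\delta$ on $X$ and $L_\sigma1\ge1-2\delta$ on $\Omega$. Set $j:=\lceil42/\varepsilon\rceil$. We claim that w.h.p., for $j\le n\le2j$ and all admissible times, equal or not,
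$$\|L_{\sigma_1}\cdots L_{\sigma_n}-K^{n-1}L_{\sigma_n}\|\le\delta^{1/9}. \tag{14}$$

The product is an integral over paths $x\sim y_1\sim\cdots\sim y_{n-1}\sim z$. By (8), paths in which two of the $y_i$ are near have total weight at most $\lambda^CR^4\alpha^{-\varepsilon}\le\delta$. Let $P(x,z)$ be the kernel of the remaining paths, with respect to the measure $\mathbf 1_\Omega w_{\sigma_n}d\mu$ for $z$. We bound $P(x,z)$ by Lemma 9, using $\mathbf 1_\Omega w_{\sigma_i}\le\tilde w_{\sigma_i}$.

The main term is at most $K^n(x,z)$. Fixing the coordinates in a nonempty set $I$ cuts the path into $|I|+1$ pieces, each contributing at most 1. If $|I|\ge6/\varepsilon$, the coefficient of this term is at most $\alpha^{-2}$. Otherwise some piece has length at least 6, and contributes at most $C/\alpha$ by (5). Since also $K^n\le C/\alpha$, we obtain
$$P(x,z)\le K^n(x,z)+C\delta^{1/8}/\alpha .$$

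Now $P(x,\cdot)$ is supported on rods with centers within $2n\alpha$ of $p_x$. This set has $w_{\sigma_n}$-mass $O(\alpha)$, as one sees by integrating the bound $w_{\sigma_n}(N(y))\le2$ over a slightly larger set. So the signed measure
$$(P(x,\cdot)-K^n(x,\cdot))\mathbf 1_\Omega w_{\sigma_n}\,d\mu$$
has positive part of mass $O(\delta^{1/8})$. For $x\in\Omega$, its total mass is at least $-C\delta$, by the bounds on $L_\sigma1$. Its total variation is therefore $O(\delta^{1/8})$, which proves (14).

For $n>2j$, apply (14) to the first $j$ factors, and then apply induction to $L_{\sigma_j}\cdots L_{\sigma_n}$. The intervening factor $K$ gives mass at most $\lambda^CR^4\alpha^{-3}$ to $X\setminus\Omega$, by (11). It follows that for every $n\ge j$, the left side of (14) is at most $4^n\delta^{1/9}$.

Expand
$$\Phi(\sigma',\sigma)=\sum_{n\ge0}(-1)^n\int_{\sigma'>\sigma_1>\cdots>\sigma_n>\sigma}L_{\sigma_1}\cdots L_{\sigma_n}\,d\sigma_1\cdots d\sigma_n .$$
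Replacing each product with $n\ge1$ by $K^{n-1}L_{\sigma_n}$ turns this into
$$\mathrm{Id}-\int_\sigma^{\sigma'}e^{-(\sigma'-\theta)K}L_\theta\,d\theta .$$
With $l:=\sigma'-\sigma$, the error is at most $C(1+l)^j+\delta^{1/9}e^{4l}$. By Lemma 6, the required bound holds when $l\le\frac1{36}\log(1/\delta)$. An interval of length at most $3\lambda$ is the union of boundedly many such intervals, so the first assertion follows. The second is proved in the same way, with every $\sigma_i$ in the products equal to $\tau_0$. $\square$

PROOF OF PROPOSITION 7. Assume the conclusions of Lemmas 10–12. By (13), $h_\sigma=g_\sigma-\xi_\sigma$, where
$$g_\sigma:=-\int_0^\sigma K(w_\theta h_\theta)\,d\theta,\qquad\xi_\sigma(y):=\mathcal M_\sigma(N(y)).$$
Before time $\zeta$ we have $|h|\le1$, so $|g|$ and $|\xi|$ are $O(\lambda)$.

Fix $\tau\le\zeta\wedge\tau_0$, with $\Omega$ as above. On $\Omega$, for almost all $\sigma<\tau$,
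$$\frac{dg_\sigma}{d\sigma}=-L_\sigma g_\sigma+S_\sigma,\qquad S_\sigma:=K(w_\sigma\xi_\sigma)-K(\mathbf 1_{X\setminus\Omega}w_\sigma g_\sigma).$$
Let $r(\sigma)$ be the largest element of $\mathcal R$ not exceeding $M_\sigma^{1/7}$. By Lemma 11, $|\xi_\sigma|\le2\lambda^2/r(\sigma)$ outside $U_\sigma(r(\sigma))$. By (11), both $U_\sigma(r(\sigma))$ and $X\setminus\Omega$ have $w_\sigma$-mass at most $\lambda^CM_\sigma^{-3/7}$ in $N^+(x)$, for every site $x$. Hence $|S_\sigma|\le\lambda^CM_\sigma^{-1/7}$.

Since $1/7>0.13$, Lemma 12 gives
$$\sup_\Omega|g_\tau|\le\lambda^C\int_0^\tau e^{0.13(\tau-\sigma)}M_\sigma^{-1/7}d\sigma\le\lambda^CM_\tau^{-1/7}.$$
Thus $|h_\tau|\le\lambda^CM_\tau^{-1/7}$ outside $U_\tau(r(\tau))$. Using (11) again, for $\tau<\zeta$ and every site $x$,
$$\int_{N^+(x)}w_\tau|h_\tau|\,d\mu\le\lambda^CM_\tau^{-1/7}\le\lambda^C/R .$$

Insert this in (13), and apply Lemma 11 with $r=R$. We find that (9) holds with $\lambda^C/R=o(\delta)$ in place of $\delta$, up to and including time $\zeta\wedge\tau_0$. The configuration is constant on some interval beginning at that time, so $\zeta$ cannot be finite. $\square$

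Any measure $m$ on $X$ satisfies $m(X)=\int m(N(y))\mu(dy)$. We refer to the use of this identity as *averaging*. Averaging (11) shows that the unclean rods form a fraction $O(\delta)$ of $X$. Averaging (9) then shows that w.h.p.
$$w_\tau(X)=(1+O(\delta))\mu(X),\qquad\tau\le\tau_0. \tag{15}$$

## 5. The configuration at the end of the early stage.

Everything in this section refers to time $\tau_0$. Let $\Omega$ be the clean set. A cell containing an available rod is *live* if it is clean, and *stray* otherwise. Set
$$\nu:=\mathbf 1_\Omega w_{\tau_0}\mu,\qquad M:=Te^{-\tau_0}=\lambda^5\alpha^\varepsilon .$$
Let $\nu^+$ be the restriction of $e^{\tau_0}\mu$ to the live cells. Then $\nu\le\nu^+$, and each live cell has $\nu^+$-mass comparable to $1/M$.

LEMMA 13. *There is an absolute constant $C_0$ such that w.h.p., for all sites $x$,*
$$\nu(F)=\mu(F)+O(\delta)\qquad\text{if }x\text{ is clean and }F\in\mathcal F(x), \tag{16}$$
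$$\nu^+(N^+(x))\le C_0,\qquad\int_{N^+(x)}\nu(B(y,r_0))\,\nu(dy)\le C/M. \tag{17}$$

PROOF. The estimate (16) follows from Proposition 7 and (11).

If the cell of $y$ is live, then $N^-([y])$ is free. Also $e^{\tau_0(1-\mu(N^-([y])))}$ is bounded by an absolute constant. By Lemma 8, the density of $\nu^+$, multiplied by $\mathbf 1\{\zeta\ge\tau_0\}$ and by a small absolute constant, satisfies the hypotheses of Lemma 9. This gives the first bound in (17).

For the second, set $W(y):=M\tilde w_{\tau_0}(y)\,w_{\tau_0}(B(y,r_0))$, which is at most $C\lambda^5e^{\tau_0}$. For $y'\in B(y,r_0)$, the set $N(y)\cup N(y')$ belongs to $\mathcal F([y])$ and has measure $1+d(y,y')/2$. By Lemma 5(i),
$$T\int_{B(y,r_0)}e^{-\tau_0d(y,y')/2}\mu(dy')\le C .$$
Apply Lemma 8 to these sets, and integrate over the points $y'$. This shows that a constant multiple of $W$ satisfies the hypotheses of Lemma 9, and the bound follows. $\square$

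Let $\mathcal G$ be the event, of high probability, that $\zeta=\infty$ and that the conclusions of Lemmas 10, 12 and 13 hold.

We next group the live cells into *clusters*. Choose a maximal $(r_0/4)$-separated subset of their sites, and assign each live cell to a nearest chosen site. A cluster is the union of the cells assigned to one chosen site. It has diameter at most $r_0$, so any two of its rods overlap. Each cluster $H$ contains at most $C\lambda^5$ cells and satisfies
$$c/M\le\nu^+(H)\le C\alpha^{-\varepsilon}. \tag{18}$$

Let $\Gamma$ be the graph in which distinct clusters are adjacent if they contain overlapping rods. By Lemma 5(ii) and (17), on $\mathcal G$ the neighbors of any cluster have total $\nu^+$-mass at most $C_0$.

A live cell with site $x$ is *crowded* if some live cell has a site $x'$ near $x$ with $d(x,x')\ge r_0/12$. Suppose two distinct clusters contain near cells. Consider the sites of these cells together with the two chosen sites. They form a path of three steps between near sites, whose ends are at least $r_0/4$ apart. So one of the two clusters contains a crowded cell.

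For $k\ge3$, let $Z_k$ be the sum of $\prod_i\nu^+(H_i)$ over all ordered cycles $(H_1,\dots,H_k)$ of $\Gamma$ that contain no crowded cell.

LEMMA 14. *Set $\gamma:=r_0/15$. If $\varepsilon$ is small enough, then*
$$E[\#\{\text{crowded or stray cells}\};\mathcal G]\le\alpha^{-\gamma}\mu(X). \tag{19}$$
*Moreover, with $C$ absolute,*
$$E[Z_k;\mathcal G]\le C^k\lambda\alpha^{-1}\mu(X),\qquad k\ge3. \tag{20}$$

PROOF. There are $O(T\mu(X))$ sites, and each is near at most $\lambda^CR^4$ others. For sites $x,x'$ with $d(x,x')\ge r_0/12$, apply Lemma 8 to $N^-(x)$ and $N^-(x')\setminus N^-(x)$. The probability that $\mathcal G$ occurs and both cells are live is at most $Ce^{-\tau_0}\alpha^{-r_0/12}$. So crowded cells contribute at most $\lambda^CR^4\alpha^{\varepsilon-r_0/12}\mu(X)$ to (19).

Now suppose that $\mathcal G$ occurs and the cell with site $x$ is stray, so that $N^-(x)$ is free until time $\tau_0$. Set $D:=\bigcup_{y\in D_R(x)}D_R(y)$ and $q:=\mu(D)\le\lambda^CR^4\alpha^{-3}$. Any accepted rod $z$ lies outside $N^-(x)$, so $d(x,z)>2r_0$. There are three cases.

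(a) *Two rods of $D$ are accepted by time $\lambda$.* This has probability at most $(\alpha q)^2$.

(b) *Exactly one rod $z\in D$ is accepted by time $\lambda$, at a time $\sigma\le\lambda/2$.* Before $\sigma$, the site $x$ is clean and $N^-(x)$ is free. By Lemma 8, the probability of such a first acceptance is at most
$$\int_0^{\lambda/2}qe^\sigma\cdot Ce^{-\sigma}d\sigma\le C\lambda q .$$
Afterwards $N^-(x)\setminus N(z)$ has measure at least $r_0/2$, and must stay free and unshielded until time $\lambda$. By (9) and the martingale (10), started at $\sigma$, this has conditional probability at most $\alpha^{-r_0/5}$.

(c) *No rod of $D$ is accepted by time $\lambda/2$.* Let $z$ be the first accepted rod near $x$, with acceptance time $\sigma$. At time $\lambda/2$, the rod $z$ is clean and $N(z)\setminus N^-(x)$ is free. This set has measure at least $r_0$. Before $\sigma$, the site $x$ is clean and $N^-(x)$ is free. By Lemma 8, this case has probability at most
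$$\int_{\lambda/2}^{\tau_0}qe^\sigma\cdot Ce^{-\sigma}\alpha^{-r_0/2}d\sigma\le C\lambda q\alpha^{-r_0/2}.$$

So stray cells contribute at most $\lambda^CR^8\alpha^{-r_0/5}\mu(X)$, and (19) follows.

In a cycle counted by $Z_k$, rods from different clusters are distant. Rods $y,y'$ from consecutive clusters satisfy $K_+(y,y')=1$, by Lemma 5(ii). For $k\le\lambda^2$, Lemma 8 and (5) therefore give
$$E[Z_k;\mathcal G]\le C^k\int K_+^k(y,y)\,\mu(dy)\le C^k\lambda\alpha^{-1}\mu(X),$$
with absolute constants. For $k>\lambda^2$, use $Z_k\le C_0^k\mu(X)$ and $2^k\ge\alpha$. $\square$

## 6. Analysis of the final stage on a tree.

Condition on the process up to time $\tau_0$, and suppose that $\mathcal G$ occurs. Define a new time $s\ge0$ by
$$1+t=e^{\tau_0}(1+s).$$
Rods that were clean and available at $s=0$ now arrive with intensity $\nu(dx)\,ds$.

For a cluster $H$, let $\mathbb T_H$ be the tree of nonbacktracking walks in $\Gamma$ starting from $H$. Label each node by the cluster in which its walk ends. At each node, place an independent Poisson process of arrivals, with intensity $\nu(dx)\,ds$ restricted to its label. Two rods *conflict* if they overlap and lie at the same node or at adjacent nodes. This defines RSA on $\mathbb T_H$. Each node accepts at most one rod.

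6.1. *Solution on the tree.* For $x\in H$, let $a(x,s)$ be the probability that $x$, placed at the root of $\mathbb T_H$, conflicts with no rod accepted by time $s$.

PROPOSITION 15. *There is a constant $c_*\in(0,1/2)$ such that for $s\le s_*:=c_*M$,*
$$\frac{1+s}{\mu(X)}\int a(x,s)\,\nu(dx)=1+O\Big(\delta(1+s)^{0.13}+\frac{1+s}M\Big). \tag{21}$$
*Moreover, for each cell in $H$, the probability that some rod of the cell is still free of conflicts at the root of $\mathbb T_H$ at time $s_*$ is at most $C/M$.*

PROOF. For adjacent clusters $H,H'$, consider the branch of $\mathbb T_H$ whose top node is the child $H'$ of the root, and run RSA on this branch alone. For $y\in H'$, let $a_{HH'}(y,s)$ be the probability that $y$ has no conflict at the top node by time $s$. The probability that the top node has accepted a rod of $F$ by time $s$ is
$$\pi_{HH'}(F,s):=\int_0^s\!\!\int_{F\cap H'}a_{HH'}(y,s')\,\nu(dy)\,ds' .$$
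For $x\in H$, set
$$b(x,s):=\prod_{H'\text{ adjacent to }H}\big(1-\pi_{HH'}(N(x),s)\big).$$

Until a node accepts a rod, the branches below it evolve independently, exactly as they would alone. So for $x$ to have no conflict, it is necessary that no branch run alone accepts a rod overlapping $x$ at its top node. This is also sufficient if there is no arrival at the root. Therefore
$$e^{-s\nu(H)}b(x,s)\le a(x,s)\le b(x,s). \tag{22}$$
The same bounds hold for $a_{H''H}(x,s)$, with the factor for $H''$ omitted from $b$.

Set $\sigma:=\log(1+s)$ and $\psi_\sigma(x):=\log((1+s)b(x,s))$. Consider times $s\le M$ up to which $\|\psi\|_\infty\le\log2$ and all the quantities $\pi$ are at most $1/3$. For such times, $a_{HH'}\le3/(1+s)$. By (18), it follows that in fact
$$\pi_{HH'}(X,s)\le C\lambda\alpha^{-\varepsilon}. \tag{23}$$
Hence, for $y\in H'$,
$$(1+s)a_{HH'}(y,s)=e^{\psi_\sigma(y)}\big(1+O(\lambda\alpha^{-\varepsilon})+O(s\,\nu(B(y,r_0)))\big).$$

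Write $L:=L_{\tau_0}$, so that $Lg(x)=\int_{N(x)}g\,d\nu$. Differentiate $\log b$, and use (17), (18) and (23). Since $L1=1+O(\delta)$ by (16), we obtain
$$\frac{d\psi_\sigma}{d\sigma}=1-L(e^{\psi_\sigma})+O\Big(\lambda\alpha^{-\varepsilon}+\frac sM\Big)=-L\psi_\sigma+O\Big(\delta+\frac{e^\sigma}M+\|\psi_\sigma\|_\infty^2\Big).$$
Here $\psi$ is defined on the live cells, which carry $\nu$, so Lemma 12 applies. Since $\psi_0=0$,
$$\|\psi_\sigma\|_\infty\le C\int_0^\sigma e^{0.13(\sigma-\theta)}\Big(\delta+\frac{e^\theta}M+\|\psi_\theta\|_\infty^2\Big)d\theta .$$

Set $\chi(\sigma):=\delta e^{0.13\sigma}+e^\sigma/M$. If $\|\psi_\theta\|_\infty\le C_1\chi(\theta)$ for $\theta\le\sigma$, then the right side is at most $C_2\chi(\sigma)+C_2C_1^2\chi(\sigma)^2$, with $C_2$ independent of $C_1$. Also $\delta M^{0.13}\to0$. Take $C_1=4C_2$, and then take $c_*$ small. By continuity, for all $s\le s_*$ the provisional bounds persist and
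$$\|\psi_\sigma\|_\infty\le C_1\chi(\sigma)\le\tfrac12\log2. \tag{24}$$

Averaging (16) and (17) gives $\nu(X)=(1+O(\delta))\mu(X)$ and $\int\nu(B(x,r_0))\nu(dx)\le C\mu(X)/M$. So (21) follows from (22) and (24).

Finally, suppose some rod of the cell with site $x$ has no conflict at time $s_*$. Then no branch run alone has accepted a rod of $N^-(x)$ at its top node. By (16), $\nu(N(x)\setminus N^-(x))\le C/\lambda$. So the probability of this event is at most
$$\prod_{H'}\big(1-\pi_{HH'}(N^-(x),s_*)\big)\le b(x,s_*)\exp\big(C\lambda^{-1}\log(1+s_*)\big)\le C/M. \qquad\square$$

6.2. *Coupling with the tree.*

PROPOSITION 16. *Suppose $\varepsilon$ is small enough. For each cluster $H$, the true process can be coupled with RSA on $\mathbb T_H$ so that the following holds, except with conditional probability $p(H)$. For all $s\le s_*$, the available rods of $H$ are exactly those which were available at $s=0$ and have no conflict at the root at time $s$. Moreover,*
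$$E\Big[\sum_Hp(H);\mathcal G\Big]\le\alpha^{-\gamma/2}\mu(X).$$

PROOF. In this proof all constants are absolute.

To *decide* an arrival, list the earlier conflicting arrivals in increasing order of time. Decide them in turn, stopping as soon as one is found to be accepted. The original arrival is accepted if and only if none is found. This recursion terminates almost surely, by the chain estimate of Section 2.1 applied on the tree.

Decide all arrivals before $s_*$ at the root and its children. A node is *opened* if it is the root or one of its arrivals is decided. A node is *reached* if it is the root or its parent is opened. The opened nodes form a subtree containing the root, and the procedure inspects only reached nodes.

Reveal the arrivals at each node when it is reached. Use the true arrivals if its label is appearing for the first time, and an independent copy otherwise. Call a cluster *defective* if it contains a crowded cell, or a rod overlapping some rod of a stray cell. If the reached nodes have distinct, nondefective labels, then the procedure is also the correct procedure for the true process, and the coupling succeeds.

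We now bound the probability of opening a node. Let $v_0,\dots,v_n$ be a path from the root, with $n\ge1$ and labels $H_0,\dots,H_n$. When deciding one arrival calls for deciding another, the first rod has no conflict before the arrival time of the second. Suppose $v_n$ is opened, and take a nested sequence of calls ending there. For $1\le i\le n$, let $(x_i,s_i)$ be the last arrival of this sequence at $v_i$. Then $s_*>s_1>\cdots>s_n$, and for $i<n$ the rod $x_i$ has no conflict before time $s_{i+1}$.

In particular, none of the branches at $v_i$ off the path, run alone, accepts a rod overlapping $x_i$ at its top node before $s_{i+1}$. By (23) and (24), this event has probability at most $3/(1+s_{i+1})$, even if one more branch is left out. For given $(x_i,s_i)$, these events involve disjoint branches, so they are independent of each other and of the arrivals on the path. Set $\Lambda:=\log(1+s_*)\le2\varepsilon\lambda$. By the Mecke formula for Poisson processes,
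$$P[v_n\text{ is opened}]\le s_*\frac{(3\Lambda)^{n-1}}{(n-1)!}\prod_{i=1}^n\nu(H_i). \tag{25}$$

For two nodes, apply this argument to the first path and to the part of the second path lying off the first. At the node where the paths separate, leave out both branches. The probability that both nodes are opened is then at most the product of the two corresponding expressions (25), an empty part contributing 1.

Now take nodes $v,v'$, possibly equal. Let $S$ be the union of their paths to the root, and let $n$ be the number of nodes in $S$. Apply the preceding bound to their parents. At most three nodes of $S$ are missing from the product, and by (18) each can be included at a cost $CM$. Writing $\nu^+(v'')$ for the mass of the label of $v''$, we get
$$P[v,v'\text{ are reached}]\le CM^5\kappa_n\prod_{v''\in S}\nu^+(v''),\qquad\kappa_n:=\max_{(n-5)\vee0\le i\le n}\frac{(6\Lambda)^i}{i!}. \tag{26}$$
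For each absolute $C$ there is an absolute $C'$ such that
$$M^5\sum_nC^n\kappa_n\le\alpha^{C'\varepsilon}. \tag{27}$$

It remains to sum (26) over all roots and both kinds of failure.

First suppose a node with a defective label is reached. Summing backwards along its path costs at most $C_0$ per step. By Lemma 5(ii) and (17), the defective clusters have total $\nu^+$-mass at most $C_0$ times the number of crowded or stray cells. By (19) and (27), these failures contribute at most $\alpha^{C\varepsilon-\gamma}\mu(X)$ in mean.

Otherwise, two reached nodes have the same label, and no reached label is defective. Choose such a pair at minimal distance $k$. The path between them is nonbacktracking and has no other repeated label. So $k\ge3$, and its labels form a cycle counted by $Z_k$. The set $S$ consists of this path together with the path joining it to the root. For given $n$, there are at most $n^2$ choices of $k$ and of the junction. Summing backwards from the junction to the root again costs at most $C_0$ per step, and the repeated label costs at most $C_0$. By (20) and (27), these failures contribute at most $\alpha^{C\varepsilon-1}\mu(X)$ in mean.

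Since $C$ and $\gamma$ are absolute, the result follows for small $\varepsilon$. $\square$

## 7. Proof of the main results.

PROOF OF THEOREM 2. Fix $\varepsilon$ small enough for Lemma 14 and Proposition 16, and set
$$t_0:=e^{\tau_0}-1,\qquad t_*:=e^{\tau_0}(1+s_*)-1 .$$
Then $cT\le t_*\le T$. By Section 2.4, for $t\le T$ we may compute $P[x\in A_t]$ in $\mathbb R^3$ as $E\mu(A_t)/\mu(X)$ on the torus, with negligible error. The complement of $\mathcal G$ is also negligible.

By (15), $\rho(t)=\log(1+t)+O(\lambda\delta)$ for $t\le t_0$. For $t_0\le t\le t_*$, we use $dt=e^{\tau_0}ds$ to write $\rho(t)-\rho(t_0)$ as an integral over $s$.

By (19), stray cells contribute $O(\alpha^{-\gamma})$ to this integral. By (18) and Proposition 16, replacing the true process by the trees changes it by at most $Cs_*\alpha^{-\varepsilon}\alpha^{-\gamma/2}=O(\alpha^{-\gamma/3})$. Integrating (21) therefore gives
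$$\rho(t)-\rho(t_0)=\log(1+s)+O\big(\alpha^{-c}+(1+s)/M\big).$$
Since $(1+s)/M=(1+t)/T$, the first assertion of the theorem holds for $t\le t_*$.

Next we count the cells that meet $A_{t_*}$. Averaging (17) shows that there are at most $CM\mu(X)$ live cells. By Proposition 15, each survives on its tree with probability at most $C/M$. Failed couplings account for at most $C\lambda^5\alpha^{-\gamma/2}\mu(X)$ further cells in mean, and stray cells for at most $\alpha^{-\gamma}\mu(X)$. So the mean number of cells meeting $A_{t_*}$ is at most $C\mu(X)$.

The rods within $d$-distance $1/\lambda$ of a given cell have measure at most $C/T$. Integrating over $x$ and returning to $\mathbb R^3$, we obtain
$$P[B(x,1/\lambda)\cap A_{t_*}\ne\varnothing]\le C/T .$$

Any two rods of $B(x,1/\lambda)$ overlap. So at most one of them is accepted after time $t_*$, and none is unless the ball meets $A_{t_*}$. Hence
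$$(\rho(\infty)-\rho(t_*))\,\mu(B(x,1/\lambda))\le C/T .$$
By Lemma 5(i), $\rho(\infty)-\rho(t_*)\le C$. This proves the second assertion. Since $t_*\ge cT$, it also extends the first to $t_*\le t\le T$. $\square$

PROOF OF THEOREM 1. By Theorem 2,
$$\rho(\infty)=\log T+O(1)=3\log\alpha+5\log\log\alpha+O(1).$$
Now apply (2). $\square$

PROOF OF THEOREM 3. Let $V_\alpha:=\{x:(p_x/\alpha,u_x)\in V\}$ and $m:=\mu(V_\alpha)=(2/\pi+o(1))\alpha|V|$. By Theorem 2, $En_\alpha(V)=(3+o(1))\lambda m$. So it suffices to show that
$$E(n_\alpha(V)-3\lambda m)_+=o(\alpha\lambda).$$

Write $n_\alpha(V)=n'+n''$, where $n'$ counts the rods accepted by time $t_0$. By Theorem 2, $En''=(\varepsilon+o(1))\lambda m$.

We may study $n'$ on the torus. Use Lemma 9 for clean rods, and average (11) over a region of diameter $O(\alpha)$ for unclean rods. Together with Proposition 7, this shows that w.h.p. $w_\sigma(V_\alpha)\le m+o(\alpha)$ for all $\sigma\le\tau_0$. So w.h.p. the compensator of $n'$ is at most $3\lambda m+o(\alpha\lambda)$, and it is always at most $\alpha^C$. The difference between $n'$ and its compensator has mean zero and variance $En'=O(\alpha\lambda)$. Hence $E(n'-3\lambda m)_+=o(\alpha\lambda)$.

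Since $\varepsilon$ may be taken arbitrarily small, the result follows. $\square$
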